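\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dict}{\mathbf{\Phi}}
\newcommand{\dexp}{\mathbf{\Phi}_{\exp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Convex programming meets nonlinear approximation\\ with rational functions and exponential sums}
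\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Near-best $n$-term approximations can be computed efficiently in dictionaries that have a Restricted Isometry Property (RIP). The two oldest dictionaries of nonlinear approximation, partial fractions and exponentials, have no such property, and least squares fitting with them is usually done by local search. We show that near-best approximation in both dictionaries is nevertheless possible in polynomial time, for arbitrary data. For any real nodes, any weights and any $p\ge1$, we compute a rational function of degree $O(n/\eps)$ whose $\ell^p$ error is within a factor $1+\eps$ of the best error at degree $n$. The same holds in every fixed number of variables, and for least squares approximation of a finite sequence by sums of $n$ exponentials, with no separation condition. The proof has two parts: a) an inequality, built on Christoffel functions, which shows that the pointwise errors of rational functions form an almost convex set; b) a reweighting scheme which uses this inequality to reduce $\ell^p$ approximation to linear programs. For $H^2$ model reduction of stable linear systems we obtain a single semidefinite program, which yields a model of order $m\ge n$ within a factor $\sqrt{(m+1)/(m+1-n)}$ of the best model of order $n$.
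\end{abstract}

\noindent\textbf{Key words:} Lebesgue-type inequality, rational approximation, exponential fitting, model reduction, Christoffel function.

\section{Introduction}\label{sec:intro}

Let $\dict=\{\varphi_\lambda\}$ be a family of vectors in a normed space, and let $\Sigma_n(\dict)$ be the set of linear combinations of at most $n$ of them. The benchmark of nonlinear approximation with the dictionary $\dict$ is
\[
\sigma_n(f,\dict):=\inf_{g\in\Sigma_n(\dict)}\|f-g\|.
\]
This paper is about algorithms that come close to this benchmark when the dictionary is highly coherent.

\subsection{Best and near-best $n$-term approximation}

Finding a best $n$-term approximation in a general dictionary is NP-hard \cite{Natarajan}. A natural substitute is an algorithm that satisfies a \emph{Lebesgue-type inequality}: for every $f$ and $n$ it returns
\begin{equation}\label{eq:Lebesgue}
g\in\Sigma_{C'n}(\dict)\qquad\text{with}\qquad \|f-g\|\le C\cdot\sigma_n(f,\dict).
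\end{equation}
Such an algorithm follows the decay of $\sigma_n(f,\dict)$, be it polynomial or exponential, without knowing it beforehand.

Gribonval and Nielsen \cite{GN} proved that, in a frame with a lower RIP of linear order, thresholding a representation of minimal $\ell^\tau$ norm attains the optimal polynomial rate. They pointed out that this gives no comparison with $\sigma_n(f,\dict)$ at a fixed $n$, and they asked when near optimal expansions can be computed efficiently if the rate is unknown. Under a suitable RIP, Orthogonal Matching Pursuit is now known to satisfy \eqref{eq:Lebesgue} \cite{Zhang,CDD}.

The classical dictionaries lie outside this theory. Already the Fourier frame of $\bC^N$ oversampled by a factor two has $k$ atoms whose lower Riesz bound is exponentially small in $k$.\footnote{Let $c$ be the coefficient vector of $(z-\mathrm i)^{k-1}$. Then $\|c\|_2^2\ge 4^{k-1}/k$, while $|\sum_l c_l e^{\pi \mathrm i lt/N}|^2\le 2^{k-1}$ for $0\le t<N$.} When poles or frequencies vary continuously, good approximations may use clusters of nearly equal atoms with huge coefficients. We prove \eqref{eq:Lebesgue} in this situation, with $C$ as close to $1$ as desired.

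\subsection{Rational approximation}

Let $x_1,\dots,x_N\in\bR^d$ be distinct nodes with weights $\mu_j>0$, and let $f\in\bC^N$. We identify a function with its vector of values at the nodes, and put
\[
\|f\|_p:=\Big(\sum_{j=1}^N\mu_j|f_j|^p\Big)^{1/p},\qquad 1\le p<\infty.
\]
Let $\cP_n$ be the space of complex polynomials of total degree at most $n$. We define
\[
\cR_n:=\{a/b:\ a,b\in\cP_n,\ b(x_j)\ne0\text{ for all }j\},\qquad
\sigma_n(f)_p:=\inf_{r\in\cR_n}\|f-r\|_p.
\]
All our bounds involve the same constant, defined for $0\le n\le m$ by
\begin{equation}\label{eq:theta}
\theta:=\binom{m+d}{d}\Big/\binom{m-n+d}{d},\qquad\text{so that}\quad \theta=\frac{m+1}{m+1-n}\ \text{ when } d=1.
\end{equation}
Our main result is the following.\footnote{Running times count bit operations. The inputs of an algorithm, including $\eps$ and $\eta$, have rational real and imaginary parts. The additive error $\eta$ therefore costs only a polynomial in $\log(1/\eta)$. Some such term is needed, since the infimum may be zero and not attained.}

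\begin{theorem}\label{th:rational}
Fix a rational $p\ge1$. There is a deterministic algorithm which, given the nodes, the weights, the data $f$, integers $0\le n\le m$ and $\eps,\eta\in(0,1)$, returns $r\in\cR_{2m}$ with
\[
\|f-r\|_p\le(1+\eps)\,\theta^{1/p}\,\sigma_n(f)_p+\eta.
\]
Its running time is polynomial in the length of the input, in $\binom{2m+d}{d}$ and in $1/\eps$.
\end{theorem}

For least squares in one variable, the choice $m=2n-1$ gives a degree below $4n$ and a factor $(1+\eps)\sqrt2$. In general $\theta\le\exp(dn/(m-n+1))$, so that degree $O(dn/\eps)$ gives a factor $1+\eps$. The constants do not depend on the number or the position of the nodes, on the weights, or on the poles of a best approximation.

Uniform approximation by real rational functions with positive denominator reduces to linear inequalities, as has been known since the work of Cheney and Loeb \cite{CL}, \cite[Chapter 5]{Cheney}. For $p<\infty$ the objective is a sum of ratios and may have many local minima \cite{Braess}. The methods in common use, such as the Sanathanan--Koerner iteration \cite{SK}, vector fitting \cite{GSem} and the AAA algorithm \cite{AAA}, are very effective in practice but come with no bound of the form \eqref{eq:Lebesgue}. We know of no earlier polynomial time algorithm with such a bound for any finite $p$, even in one variable.

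\subsection{Exponential sums}

Consider in $\bC^N$, with the Euclidean norm, the dictionary
\[
\dexp:=\{\varphi_\lambda=(1,\lambda,\dots,\lambda^{N-1}):\ \lambda\in\bC\}.
\]
It contains every oversampled Fourier frame. Best $n$-term approximation in $\dexp$ is the least squares form of Prony's problem. The set $\Sigma_n(\dexp)$ is not closed, and we allow approximants in its closure, where exponents may coalesce or escape to infinity.

\begin{theorem}\label{th:prony}
There is a deterministic algorithm which, given $y\in\bC^N$, integers $0\le n\le m\le N$ and $\eps,\eta\in(0,1)$, returns $g\in\overline{\Sigma_{2m+1}(\dexp)}$ with
\[
\|y-g\|\le(1+\eps)\sqrt{\frac{m+1}{m+1-n}}\ \sigma_n(y,\dexp)+\eta.
\]
Its running time is polynomial in the length of the input and in $1/\eps$.
\end{theorem}

The vector $g$ comes with a rational function whose partial fractions give the exponents and the amplitudes.

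The closest earlier results are those on Fourier-sparse interpolation without a frequency gap. Chen, Kane, Price and Song \cite{CKPS} compete with sums of $n$ undamped sinusoids on an interval up to a constant factor, using a number of terms polynomial in $n$ and in the logarithm of the precision. Song, Sun, Weinstein and Zhang \cite{SSWZ} reduce this number to $n^4$, up to logarithmic factors. Those algorithms read few samples, whereas ours reads all of $y$ and may use damped terms. In return, the number of terms is linear in $n$, it does not depend on the precision, and the factor can be $1+\eps$. For Gaussian noise, Ostrovskii \cite{Ostrovskii} gives a tractable and nearly minimax estimator of an exponential sum. The estimate there is not itself a short exponential sum.

\subsection{Complex nodes}

The doubling of the degree in Theorem~\ref{th:rational} comes from multiplying by the conjugate of the denominator. This step is also the reason why the nodes are real. In one variable, both restrictions can be removed at the price of a logarithm.

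\begin{theorem}\label{th:complex}
Let the nodes be arbitrary distinct complex numbers, and let $\theta=(m+1)/(m+1-n)$. There is a randomized polynomial time algorithm which, with probability at least $1/2$, returns $r\in\cR_m$ with
\[
\|f-r\|_2\le3\sqrt{\theta\log(22N)}\ \sigma_n(f)_2+\eta.
\]
\end{theorem}

With $m=n\ge1$, the degree does not increase at all and the factor is $O(\sqrt{n\log N})$. The same factor is obtained for exponential sums with $n+1$ terms (Remark~\ref{rem:prony}).

\subsection{Stable systems}

In model reduction the approximant has to be stable. A \emph{stable system of order $N$} is a matrix function
\[
F(z)=C(zI-A)^{-1}B=\sum_{t\ge0}CA^tB\,z^{-t-1},
\]
where $A$ is an $N\times N$ matrix of spectral radius less than one. Its $H^2$ norm is given by $\|F\|^2=\sum_t\|CA^tB\|_{\mathrm F}^2$, where $\|\cdot\|_{\mathrm F}$ is the Frobenius norm. Let $\sigma_n(F)$ be the distance from $F$ to the stable systems of order at most $n$. For scalar $F$ this is the error of best $n$-term approximation by Szeg\H{o} kernels. After removing unobservable states and changing the basis, we may assume
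\begin{equation}\label{eq:normal}
A^*A+C^*C=I.
\end{equation}

\begin{theorem}\label{th:H2}
Assume \eqref{eq:normal}. Let $0\le n\le m<N$ and $\theta=(m+1)/(m+1-n)$, and consider the semidefinite program in a Hermitian $N\times N$ matrix $Y$,
\begin{equation}\label{eq:SDP}
\rho_n(F)^2:=\min\big\{\tr(B^*YB):\ A^*YA\preceq Y\preceq I,\ \ \tr Y\ge N-n\big\}.
\end{equation}
Then $\rho_n(F)\le\sigma_n(F)$. Moreover, from any feasible $Y$ and any $\eta>0$, one spectral factorization and one Hankel-norm approximation produce a stable system $\widehat F$ of order at most $m$ with
\[
\|F-\widehat F\|^2\le\theta\cdot\tr(B^*YB)+\eta.
\]
In particular, an optimal $Y$ gives $\|F-\widehat F\|^2\le\theta\,\sigma_n(F)^2+\eta$.
\end{theorem}

The factor on the error is $\sqrt2$ at order $2n-1$ and $\sqrt{n+1}$ at order $n$, for any number of inputs and outputs.

Approximation in the Hankel norm is solved exactly by the theorem of Adamjan, Arov and Krein \cite{AAK} and by Glover's algorithm \cite{Glover}. For the $H^2$ norm, the standard algorithms look for solutions of the first order conditions of Meier and Luenberger \cite{ML}; see \cite{BCO,GAB}. Baratchart and Seyfert \cite{BS} related the two problems through an outer weight, which depends on the unknown solution. The program \eqref{eq:SDP} finds a weight that is good enough. A relaxation with a guarantee for the uniform norm is given by Sou, Megretski and Daniel \cite{SMD}; it uses positive denominators, as we do in Theorem~\ref{th:rational}.

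\subsection{Almost convexity of the error}

An average of $K$ rational functions of degree $n$ has degree $Kn$. The principle behind our results is that the \emph{errors} can be averaged at a cost in degree that does not depend on $K$.

\begin{theorem}\label{th:convex}
Let the nodes lie in $\bR^d$, let $1\le p<\infty$ and $0\le n\le m$. Let $r_1,\dots,r_K\in\cR_n$, and let $c_1,\dots,c_K\ge0$ have sum one. If the positive numbers $w_j$ satisfy
\[
w_j^p>\theta\sum_{k=1}^Kc_k|f_j-r_k(x_j)|^p,\qquad 1\le j\le N,
\]
then there are $P,Q\in\cP_{2m}$ such that $Q(x_j)>0$ and $|f_j-P(x_j)/Q(x_j)|<w_j$ for all $j$.
\end{theorem}

The constant is best possible in one variable, as the following example shows.

\begin{example}\label{ex:spikes}
Take the nodes $1,2,\dots,3m+4$. Let $f$ be one at the $m+1$ multiples of three, and zero at the other nodes. A function of degree $n$ can fit any $n$ of these spikes with arbitrary accuracy. Averaging over all such choices shows that Theorem~\ref{th:convex} fails for every constant smaller than $(m+1)/(m+1-n)$.
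\end{example}

The same ratio governs the choice of $m$ columns of a matrix to compete with its best approximation of rank $n$ \cite{GSin}.

Theorem~\ref{th:convex} and the example are proved in Section~\ref{sec:christoffel}. In Section~\ref{sec:reweight} we turn that proof into an algorithm and obtain Theorems~\ref{th:rational} and~\ref{th:prony}. Sections~\ref{sec:complex} and~\ref{sec:hardy} contain the proofs of Theorems~\ref{th:complex} and~\ref{th:H2}.

\subsection{Conclusion and discussion}

Good conditioning of sparse expansions is one reason for near-best approximation to be tractable. Our results give a second reason, which is algebraic. A fraction $a/b$ can be rewritten as $ag/bg$, and the multiples $bg$ fill most of $\cP_m$ when $m$ is a large multiple of $n$. A quantity computed from $\cP_m$ therefore controls all denominators $b$ at once.

Several questions are left open. We do not compute best approximations, and we do not know whether a constant factor is possible in polynomial time with no increase in degree. We do not control the coefficients of the expansion, so the $\ell^\tau$ form of the question in \cite{GN} is not settled here. It would be interesting to remove the logarithm from Theorem~\ref{th:complex}, and to obtain undamped exponentials in Theorem~\ref{th:prony} when the competitors are undamped. Finally, we have not tried to optimize the running times or to address floating point arithmetic.

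\section{Pointwise tolerances and Christoffel functions}\label{sec:christoffel}

In this section the nodes lie in $\bR^d$. Fix $0<\delta\le1$, and choose a set $Z$ of $O(1/\delta)$ points with rational coordinates on the unit circle $\bT$, such that
\[
|z|\le(1+\delta)\max_{\zeta\in Z}\re(\zeta z),\qquad z\in\bC.
\]
Given tolerances $w\in(0,\infty)^N$, we look for a polynomial $P\in\cP_{2m}$ and a \emph{real} polynomial $Q\in\cP_{2m}$ with
\begin{equation}\label{eq:LP}
\re\big[\zeta\big(f_jQ(x_j)-P(x_j)\big)\big]<w_jQ(x_j),\qquad 1\le j\le N,\quad\zeta\in Z.
\end{equation}
This is a finite system of strict homogeneous linear inequalities. The next lemma shows that its failure gives a lower bound on the error of every function in $\cR_n$.

\begin{lemma}\label{le:alternative}
Let $0\le n\le m$ and $1\le p<\infty$.
\begin{itemize}
\item[(a)] If $(P,Q)$ solves \eqref{eq:LP}, then $Q(x_j)>0$ and $|f_j-P(x_j)/Q(x_j)|<(1+\delta)w_j$ for all $j$.
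\item[(b)] If \eqref{eq:LP} has no solution, there is a probability vector $\pi\in\bR^N$ such that
\begin{equation}\label{eq:cut}
\sum_{j=1}^N\pi_j\Big(\frac{|f_j-r(x_j)|}{w_j}\Big)^p\ge\frac1\theta\qquad\text{for all }r\in\cR_n.
\end{equation}
\end{itemize}
For rational inputs, one of $(P,Q)$ or $\pi$ can be computed in time polynomial in the length of the input, in $\binom{2m+d}{d}$ and in $1/\delta$.
\end{lemma}

\begin{proof}
By the choice of $Z$, a solution satisfies $|f_jQ(x_j)-P(x_j)|<(1+\delta)w_jQ(x_j)$. This gives (a).

Suppose there is no solution. By Gordan's theorem of the alternative, there are numbers $\nu_{j,\zeta}\ge0$, not all zero, such that
\begin{equation}\label{eq:gordan}
\sum_{j}\nu_jQ(x_j)=\sum_{j,\zeta}\frac{\nu_{j,\zeta}}{w_j}\re\big[\zeta\big(f_jQ(x_j)-P(x_j)\big)\big],
\qquad\text{where }\nu_j:=\sum_\zeta\nu_{j,\zeta},
\end{equation}
for all $P\in\cP_{2m}$ and all real $Q\in\cP_{2m}$. Consider the subspaces
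\[
U_k:=\big\{(\sqrt{\nu_j}\,g(x_j))_{j}:\ g\in\cP_k\big\}\subset\bC^N,\qquad h(k):=\dim U_k\ge1.
\]
Let $\ell_1,\dots,\ell_N$ be the diagonal entries of the orthogonal projection onto $U_m$. Thus $\ell_j$ is $\nu_j$ divided by the Christoffel function of $\nu$ at $x_j$, whenever $\nu_j>0$. These entries have sum $h(m)$, and we set $\pi_j:=\ell_j/h(m)$.

Now take any $r=a/b\in\cR_n$, and write $e_j:=|f_j-r(x_j)|$. Since $b$ vanishes at no node, the subspace
\[
V:=\big\{(\sqrt{\nu_j}\,b(x_j)g(x_j))_{j}:\ g\in\cP_{m-n}\big\}\subset U_m
\]
has dimension $h(m-n)$. Choose $g_1,\dots,g_{h(m-n)}\in\cP_{m-n}$ that give an orthonormal basis of $V$. Writing $\bar g$ for the polynomial with conjugate coefficients, we put
\[
S:=\sum_kg_k\bar g_k,\qquad Q:=b\bar b\,S,\qquad P:=a\bar b\,S.
\]
Both $P$ and $Q$ lie in $\cP_{2m}$, and $Q$ is real and nonnegative on $\bR^d$. The numbers $\kappa_j:=\nu_jQ(x_j)$ are the diagonal entries of the orthogonal projection onto $V$. Hence
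\begin{equation}\label{eq:kappa}
0\le\kappa_j\le\ell_j,\qquad\sum_j\kappa_j=h(m-n).
\end{equation}
We also have $|f_jQ(x_j)-P(x_j)|=e_jQ(x_j)$. Inserting this pair in \eqref{eq:gordan} gives
\[
\sum_j\kappa_j\le\sum_j\kappa_j\frac{e_j}{w_j}.
\]
By Jensen's inequality, the same holds with $(e_j/w_j)^p$ in place of $e_j/w_j$. Using \eqref{eq:kappa} we obtain
\[
\sum_j\pi_j\Big(\frac{e_j}{w_j}\Big)^p\ \ge\ \frac1{h(m)}\sum_j\kappa_j\Big(\frac{e_j}{w_j}\Big)^p\ \ge\ \frac{h(m-n)}{h(m)}\ \ge\ \frac1\theta.
\]
The last step is proved in Appendix~\ref{app:hilbert}. For $d=1$ it is immediate, because $h(k)$ is the smaller of $k+1$ and the size of the support of $\nu$.

It remains to consider the computation. A strict homogeneous system $Mv<0$ is solvable if and only if $Mv\le-\mathbf 1$ is. Linear programming therefore yields, in polynomial time, either a solution or rational multipliers $\nu_{j,\zeta}$ \cite{GLS}. If $v_j$ is the vector of monomials of degree at most $m$ evaluated at $x_j$, then
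\[
\ell_j=\nu_j\,v_j^*\Big(\sum_l\nu_lv_lv_l^*\Big)^{+}v_j,
\]
where $+$ denotes the pseudo-inverse. This is computed by rational linear algebra.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:convex}]
For small $\delta$, the hypothesis still holds for $w'=w/(1+\delta)$. Suppose \eqref{eq:LP} has no solution for $w'$. Averaging \eqref{eq:cut} over the functions $r_k$ gives
\[
\frac1\theta\le\sum_j\frac{\pi_j}{(w_j')^p}\sum_kc_k|f_j-r_k(x_j)|^p<\frac1\theta,
\]
which is impossible. So there is a solution, and Lemma~\ref{le:alternative}(a) applies.
\end{proof}

\begin{remark}
The proof of \eqref{eq:cut} uses only that $b\bar b\,r\in\cP_{2n}$ for some $b\in\cP_n$ without zeros at the nodes. For $d=1$, this holds for every real rational function of degree at most $2n$ without real poles. The approximant of Theorem~\ref{th:rational}, which has degree $2m$, therefore competes with all these functions as well. For them, the ratio of the degrees is only $m/n$.
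\end{remark}

\subsection{Verification of Example~\ref{ex:spikes}}

For a set $J$ of $n$ spikes and $0<\tau<1$, let
\[
r_J(x):=\sum_{s\in J}\frac{\tau}{x-s+\tau}\in\cR_n.
\]
As $\tau\to0$, the average of $|f-r_J|^p$ over all $J$ tends to $1-n/(m+1)=1/\theta$ at each spike, and to zero at the other nodes.

Suppose Theorem~\ref{th:convex} held with a constant $\theta'<\theta$, and put $c:=(\theta'/\theta)^{1/p}<1$. We apply it with tolerances that tend to $c$ at the spikes and to zero elsewhere. We normalize the resulting pairs by $\max_jQ(x_j)=1$ and pass to a convergent subsequence. In the limit we get $P,Q\in\cP_{2m}$, where $Q\ne0$ is real and nonnegative at the nodes, $|Q-P|\le cQ$ at the spikes, and $P=0$ at the other $2m+3$ nodes.

It follows that $P=0$, and that $Q$ vanishes at each spike $s$. Since $Q(s\pm1)\ge0$, it has at least two zeros in $[s-1,s+1]$, counted with multiplicity. These intervals are disjoint, so $Q$ has $2m+2$ zeros. This is a contradiction.

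\section{From pointwise tolerances to $\ell^p$ approximation}\label{sec:reweight}

If we knew the pointwise errors of a best approximation, we could use them as tolerances in \eqref{eq:LP}. Lemma~\ref{le:alternative} allows us to search for them, since each failure indicates where the tolerances should be raised. Lawson's algorithm \cite{Lawson} solves a uniform problem through a sequence of weighted least squares problems, and we proceed in the opposite direction. The analysis is the usual one for multiplicative weights \cite{AHK}. Letting a failed attempt supply a valid inequality is the round-or-cut strategy of combinatorial optimization \cite{CFLP}.

We state the step in a form that also serves in Section~\ref{sec:complex}.

\begin{lemma}\label{le:reweight}
Let $\cE\subset[0,\infty)^N$ be nonempty, and put $\sigma:=\inf_{e\in\cE}\|e\|_p$. Let $\Theta\ge1$, $0<\delta\le1$ and $t_0>0$. Suppose that we have a test which, given $w\in(0,\infty)^N$, either accepts $w$ or returns a probability vector $\pi$ with
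\[
\sum_j\pi_j(e_j/w_j)^p\ge1/\Theta\qquad\text{for all }e\in\cE.
\]
Then, with $O\big(\delta^{-4}N\log(2N)\log(2+\Theta\sigma/t_0)\big)$ calls to the test, we can find an accepted $w$ with
\[
\|w\|_p\le\max\big\{2t_0,\ (1+\delta)^5\,\Theta^{1/p}\sigma\big\}.
\]
For fixed rational $p$, rational inputs and a polynomial time test, the total time is polynomial in the length of the input and in this bound on the number of calls.
\end{lemma}

\begin{proof}
Put $\alpha:=\delta^2/(2N)$ and $T:=\lceil\log(2N)/(\alpha\delta)\rceil$. We first describe a \emph{run with budget $t>0$}. It starts from the uniform probability vector $u^{(0)}$ and repeats the following steps for $s=0,\dots,T-1$.
\begin{itemize}
\item[1.] Let $w_j$ be the smallest integer power of $1+\delta$ with $\mu_jw_j^p\ge t^pu_j^{(s)}$.
\item[2.] Call the test. If it accepts $w$, stop. Otherwise let $\pi^{(s)}$ be its output.
\item[3.] Set
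\[
\tilde\pi^{(s)}_j:=\frac{\pi_j^{(s)}+\delta/N}{1+\delta},\qquad
u^{(s+1)}:=\frac{u^{(s)}+\alpha\tilde\pi^{(s)}}{1+\alpha}.
\]
\end{itemize}
Each $u^{(s)}$ is a probability vector. Hence every $w$ tested during the run has $\|w\|_p\le(1+\delta)t$.

Suppose that all $T$ calls reject. The entries of $u^{(0)}$ and of each $\tilde\pi^{(s)}$ are at least $\delta/(2N)$, and so are those of each $u^{(s)}$. It follows that $\alpha\tilde\pi_j^{(s)}/u_j^{(s)}\le\delta$. Since $\log(1+x)\ge x/(1+\delta)$ on $[0,\delta]$, we have for each $j$
\[
\log N\ \ge\ \log\frac{u_j^{(T)}}{u_j^{(0)}}
=\sum_{s<T}\log\Big(1+\alpha\frac{\tilde\pi_j^{(s)}}{u_j^{(s)}}\Big)-T\log(1+\alpha)
\ \ge\ \frac{\alpha}{1+\delta}\sum_{s<T}\frac{\tilde\pi_j^{(s)}}{u_j^{(s)}}-\alpha T.
\]
By the choice of $T$, and because $\pi^{(s)}\le(1+\delta)\tilde\pi^{(s)}$, this gives
\begin{equation}\label{eq:regret}
\frac1T\sum_{s<T}\frac{\pi_j^{(s)}}{u_j^{(s)}}\le(1+\delta)^3,\qquad1\le j\le N.
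\end{equation}
On the other hand, the rejection at step $s$ implies that for every $e\in\cE$,
\[
\frac{t^p}\Theta\le\sum_j\mu_je_j^p\,\frac{\pi_j^{(s)}}{u_j^{(s)}}.
\]
We average over $s$, apply \eqref{eq:regret} and take the infimum over $e$. We conclude that a run can fail only if
\begin{equation}\label{eq:fail}
t^p\le(1+\delta)^3\,\Theta\,\sigma^p.
\end{equation}

We now perform runs with the budgets $t_k=(1+\delta)^kt_0$, $k=0,1,\dots$, until one succeeds. By \eqref{eq:fail}, this takes $O(\delta^{-1}\log(2+\Theta\sigma/t_0))$ runs. If the first run succeeds, then $\|w\|_p\le2t_0$. Otherwise, \eqref{eq:fail} holds for the last unsuccessful budget $t_{k-1}$, and $\|w\|_p\le(1+\delta)^2t_{k-1}\le(1+\delta)^5\Theta^{1/p}\sigma$.

Finally we bound the size of the numbers. Each $w_j$ is a power of $1+\delta$ between $t(\delta/(2N\mu_j))^{1/p}$ and $2t\mu_j^{-1/p}$. Its length thus has a polynomial bound that does not depend on $s$, and so does the length of $\pi^{(s)}$. The vector $u^{(s)}$ is a combination of $u^{(0)}$ and at most $T$ such vectors, with coefficients of polynomial length. It has polynomial length too.
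\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rational}]
Take $\delta=\eps/10$, $t_0=\eta/4$, $\Theta=\theta$ and $\cE=\{|f-r|:r\in\cR_n\}$. Then $\sigma=\sigma_n(f)_p\le\|f\|_p$. The test accepts $w$ when \eqref{eq:LP} is solvable, and otherwise returns the vector $\pi$ of Lemma~\ref{le:alternative}(b). Let $w$ be given by Lemma~\ref{le:reweight}, and let $r=P/Q$ be the corresponding solution. By Lemma~\ref{le:alternative}(a), $r\in\cR_{2m}$ and
\[
\|f-r\|_p\le(1+\delta)\|w\|_p\le\max\big\{\eta,\ (1+\delta)^6\theta^{1/p}\sigma_n(f)_p\big\}.
\]
Since $(1+\eps/10)^6\le1+\eps$, the proof is complete.
\end{proof}

\begin{remark}
By \eqref{eq:fail}, every unsuccessful run certifies a lower bound on $\sigma_n(f)_p$.
\end{remark}

Exponential sums become rational functions under the discrete Fourier transform. To keep all numbers rational, we use a slightly perturbed Fourier basis.

\begin{proof}[Proof of Theorem~\ref{th:prony}]
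Let $\delta=\eps/10$. Choose rational numbers $x_1,\dots,x_N$ such that the points
\[
z_j:=\frac{1+\mathrm ix_j}{1-\mathrm ix_j}\in\bT
\]
satisfy $|z_j-e^{2\pi\mathrm ij/N}|\le\delta/N^2$. These points are distinct. Put $\Pi(z):=\prod_j(z-z_j)$, and define
\[
\cL f:=\sum_{j=1}^N\frac{f_j}{\Pi'(z_j)}\,\varphi_{z_j},\qquad\mu_j:=\frac{N}{|\Pi'(z_j)|^2}.
\]
The matrix with columns $\varphi_{z_j}$ differs from the Fourier matrix by at most $\delta/N$ in each entry, hence by at most $\delta$ in operator norm. All singular values of the Fourier matrix equal $\sqrt N$, and so
\begin{equation}\label{eq:riesz}
(1-\delta)\|f\|_2\le\|\cL f\|\le(1+\delta)\|f\|_2,\qquad f\in\bC^N.
\end{equation}
If $\lambda$ is not one of the $z_j$, Lagrange interpolation of $1,z,\dots,z^{N-1}$ gives
\begin{equation}\label{eq:lagrange}
\varphi_\lambda=\Pi(\lambda)\cdot\cL\Big(\frac1{\lambda-z_j}\Big)_{j}.
\end{equation}
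The substitution $z=(1+\mathrm ix)/(1-\mathrm ix)$ preserves the degree of a rational function. Thus a dense subset of $\Sigma_n(\dexp)$ lies in $\cL\cR_n$, where $\cR_n$ refers to the real nodes $x_j$. For $f:=\cL^{-1}y$ we deduce from \eqref{eq:riesz} that $\sigma_n(f)_2\le\sigma_n(y,\dexp)/(1-\delta)$.

We apply Theorem~\ref{th:rational} to $f$, with $p=2$ and with $\delta,\eta/2$ in place of $\eps,\eta$. Let $r$ be the result, and put $g:=\cL r$. Then
\[
\|y-g\|\le\frac{(1+\delta)^2}{1-\delta}\sqrt\theta\,\sigma_n(y,\dexp)+\eta\le(1+\eps)\sqrt\theta\,\sigma_n(y,\dexp)+\eta.
\]
In the variable $z$ we have $r=a/b$, where $a$ and $b$ have degree at most $2m$ and $b(z_j)\ne0$. The polynomial $b$ is a limit of polynomials $\tilde b$ of degree $2m+1$ with simple zeros, none of them at a point $z_j$. Each $a/\tilde b$ is a combination of $2m+1$ fractions $1/(\lambda-z)$. By \eqref{eq:lagrange}, $g$ lies in the closure of $\Sigma_{2m+1}(\dexp)$.
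\end{proof}

\section{Complex nodes and random denominators}\label{sec:complex}

We now work in one variable, with distinct nodes $z_1,\dots,z_N\in\bC$ and with $p=2$. We may assume $N>m+1$, since otherwise a polynomial of degree at most $m$ interpolates $f$. We identify a pair $v=(a,b)\in\cP_m\times\cP_m$ with its coefficient vector. Given tolerances $w$, consider the Hermitian forms
\[
B_j(v):=|b(z_j)|^2,\qquad E_j(v):=\frac{|f_jb(z_j)-a(z_j)|^2}{w_j^2},
\]
and use the same letters for their matrices. A single pair with $E_j(v)<B_j(v)$ for all $j$ would meet the tolerances. We ask only for a distribution of pairs that satisfies these inequalities in the mean.

\begin{lemma}\label{le:complex}
Let $0<\delta\le1$. For rational inputs, one can compute in polynomial time a rational $\tau>0$ and one of the following:
\begin{itemize}
\item[(a)] a matrix $X\succeq0$ of trace one with $\tr X(B_j-E_j)\ge\tau$ for all $j$;
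\item[(b)] a probability vector $\pi$ with $\sum_j\pi_j|f_j-r(z_j)|^2/w_j^2\ge1/((1+\delta)\theta)$ for all $r\in\cR_n$.
\end{itemize}
\end{lemma}

\begin{proof}
For a set $J$ of $m+1$ indices, let $a_J\in\cP_m$ interpolate $f$ on $J$, and put $v_J:=(a_J,1)$. The form $\sum_{j\in J}(B_j+E_j)$ is positive definite, because it vanishes only if $a$ and $b$ both have $m+1$ zeros. By Cramer's rule we can compute a number $D\ge1$ of polynomial length such that, for all $J$,
\[
\sum_{j\in J}(B_j+E_j)\succeq I/D,\qquad|v_J|^2\le D,\qquad\max_jE_j(v_J)\le D.
\]
Put $\tau:=\delta/(18ND^2)$. By the minimax theorem,
\[
\max_{X\succeq0,\ \tr X=1}\ \min_j\ \tr X(B_j-E_j)=\min_\nu\ \lambda_{\max}\Big(\sum_j\nu_j(B_j-E_j)\Big),
\]
where $\nu$ ranges over probability vectors. Both problems are convex, and their feasible sets are bounded and contain an explicit ball in their affine hulls. The ellipsoid method finds feasible points within $\tau$ of the optimal value in polynomial time \cite{GLS}. If the matrix $X$ so found does not satisfy (a), then the common value is below $2\tau$, and the vector $\nu$ satisfies
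\begin{equation}\label{eq:dual}
B-E\preceq3\tau I,\qquad\text{where}\quad B:=\sum_j\nu_jB_j,\quad E:=\sum_j\nu_jE_j.
\end{equation}

We first absorb the term $3\tau I$. Let $J$ index the $m+1$ largest entries of $\nu$, and let $\beta$ be the smallest of these entries. Evaluating \eqref{eq:dual} at $v_J$ gives $1-N\beta D\le3\tau D\le1/2$. Hence $\beta\ge1/(2ND)$ and $B+E\succeq I/(2ND^2)$. It follows that $B-E\preceq\frac\delta3(B+E)$, and therefore
\begin{equation}\label{eq:BE}
B\preceq(1+\delta)E.
\end{equation}

We now argue as in Lemma~\ref{le:alternative}. Define $U_k$, $\ell_j$ and $\pi_j$ from $\nu$ as in that proof. Since $\nu$ has at least $m+1$ nonzero entries, $h(k)=k+1$ for $k\le m$. For $r=a/b\in\cR_n$, choose $g_1,\dots,g_{m-n+1}$ as before, and put $\kappa_j:=\nu_j\sum_k|b(z_j)g_k(z_j)|^2$. Then \eqref{eq:kappa} holds. We apply \eqref{eq:BE} to the pairs $(ag_k,bg_k)$ and sum over $k$, which gives
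\[
m-n+1\le(1+\delta)\sum_j\kappa_j\frac{|f_j-r(z_j)|^2}{w_j^2}.
\]
Since $\kappa_j\le\ell_j=(m+1)\pi_j$, this proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:complex}]
We apply Lemma~\ref{le:reweight} with $p=2$, $\delta=1/100$, $\Theta=(1+\delta)\theta$ and $t_0=\eta/(16N)$. The test accepts in case (a) of Lemma~\ref{le:complex}. We obtain tolerances $w$ and a matrix $X$ as in (a), with
\[
\|w\|_2\le\max\{2t_0,\ 1.1\sqrt\theta\,\sigma_n(f)_2\}.
\]
Let $v=(a,b)$ be a circular complex Gaussian vector with covariance $X$, and put $r:=a/b$.

Fix $j$, and let $s_j^2:=\tr XB_j\ge\tau$. Then $\xi:=b(z_j)/s_j$ is a standard complex Gaussian variable. Since $\tr XE_j\le s_j^2$, we can write
\[
\frac{f_jb(z_j)-a(z_j)}{w_js_j}=c\,\xi+c'\xi',\qquad|c|^2+|c'|^2\le1,
\]
where $\xi'$ is an independent copy of $\xi$. By the Cauchy--Schwarz inequality,
\[
R_j:=\frac{|f_j-r(z_j)|^2}{w_j^2}\le\frac{|\xi|^2+|\xi'|^2}{|\xi|^2}.
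\]
The reciprocal of the right hand side is uniform on $[0,1]$. Thus $\mathbb P(R_j>s)\le1/s$ for $s>0$, and $\mathbb E\min(R_j,8N)\le1+\log(8N)\le\log(22N)$.

Some $R_j$ exceeds $8N$ with probability at most $1/8$. By Markov's inequality, the sum $\sum_j\mu_jw_j^2\min(R_j,8N)$ exceeds $4\log(22N)\|w\|_2^2$ with probability at most $1/4$. Outside these two events,
\[
\|f-r\|_2\le2\sqrt{\log(22N)}\,\|w\|_2\le3\sqrt{\theta\log(22N)}\,\sigma_n(f)_2+\eta/2.
\]
Finally, except with probability $1/16$, we have $|b(z_j)|^2\ge\tau/(16N)$ for all $j$. In that case, generating $v$ to polynomially many bits changes the error by at most $\eta/2$. The three exceptional probabilities add up to less than $1/2$.
\end{proof}

\begin{remark}\label{rem:prony}
Using Theorem~\ref{th:complex} in place of Theorem~\ref{th:rational} in the proof of Theorem~\ref{th:prony}, we obtain $g\in\overline{\Sigma_{m+1}(\dexp)}$ with $\|y-g\|\le4\sqrt{\theta\log(22N)}\,\sigma_n(y,\dexp)+\eta$, with probability at least $1/2$.
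\end{remark}

\section{Model reduction in the Hardy space}\label{sec:hardy}

In the Hardy space the search for tolerances reduces to the single program \eqref{eq:SDP}. That program relaxes an orthogonal projection to a positive contraction with a trace constraint, a standard device in subspace approximation \cite{VVYZ}. Hankel-norm approximation then plays the role of the system \eqref{eq:LP}.

Let $H^2$ be the space of vector-valued functions in $L^2(\bT)$ whose negative Fourier coefficients vanish, and let $P_-$ be the orthogonal projection onto its complement. For a rational matrix function $\Psi$ without poles on $\bT$, the Hankel operator is $\Gamma_\Psi u:=P_-(\Psi u)$, $u\in H^2$. We use three classical facts.
\begin{itemize}
\item[(K)] \emph{Kronecker's theorem.} If $\Gamma_\Psi$ has rank at most $m$, then $P_-\Psi$ is a stable system of order at most $m$ \cite{Peller}.
\item[(S)] \emph{Spectral factorization.} A rational matrix function that is finite and positive definite on $\bT$ equals $G^*G$ there, where $G$ is square and rational, and neither $G$ nor $G^{-1}$ has a pole in the closed unit disc. The factor is obtained from an algebraic Riccati equation \cite{ZDG}.
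\item[(A)] \emph{Hankel-norm approximation.} If $\|\Gamma_\Psi u\|\le\|u\|$ on a closed subspace of codimension at most $m$, there is a rational $R$ without poles on $\bT$ such that $\Gamma_R$ has rank at most $m$ and $\|\Psi(z)-R(z)\|_{\mathrm{op}}\le1$ on $\bT$ \cite{AAK}, \cite[Chapter 4]{Peller}. It is given by explicit state space formulas \cite{Glover}.
\end{itemize}

The first lemma says that \eqref{eq:SDP} is a relaxation.

\begin{lemma}\label{le:relax}
Under \eqref{eq:normal} we have $\rho_n(F)\le\sigma_n(F)$.
\end{lemma}

\begin{proof}
By \eqref{eq:normal}, the map $\cO x:=(CA^tx)_{t\ge0}$ is an isometry from $\bC^N$ into a vector-valued space $\ell^2$. If $S$ is the forward shift on that space, then $\cO A=S^*\cO$.

Let $F_1=C_1(zI-A_1)^{-1}B_1$ be stable of order at most $n$, and define $\cO_1$ in the same way. Its range $W$ has dimension at most $n$ and is invariant under $S^*$. Hence $SW^\perp\subset W^\perp$. If $\Pi$ is the orthogonal projection onto $W^\perp$, this means that $S\Pi S^*\preceq\Pi$. The matrix $Y:=\cO^*\Pi\cO$ therefore satisfies
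\[
A^*YA=\cO^*S\Pi S^*\cO\preceq Y\preceq I,\qquad\tr(I-Y)\le\dim W\le n.
\]
So $Y$ is feasible. Since $\Pi\cO_1=0$, its value is
\[
\tr(B^*YB)=\|\Pi(\cO B-\cO_1B_1)\|_{\mathrm F}^2\le\|F-F_1\|^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:H2}]
In view of Lemma~\ref{le:relax}, it remains to construct $\widehat F$ from a feasible $Y$. The matrix $I-Y$ is positive semidefinite with trace at most $n$, so its $(m+1)$-st largest eigenvalue is at most $n/(m+1)$. Consequently there is a subspace $X\subset\bC^N$ of codimension $m$ with
\begin{equation}\label{eq:round}
|x|^2\le\theta\cdot x^*Yx,\qquad x\in X.
\end{equation}

Write $Y-A^*YA=K^*K$. Since $A$ is stable, $Y=\sum_{t\ge0}(A^*)^tK^*KA^t$. The stable system
\[
E(z):=K(zI-A)^{-1}B
\]
thus has $\|E\|^2=\tr(B^*YB)$. It will serve as the tolerance.

For $u=\sum_{l\ge0}u_lz^l\in H^2$, put $x(u):=\sum_{l\ge0}A^lBu_l$. Comparing Fourier coefficients shows that
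\[
\Gamma_Fu=C(zI-A)^{-1}x(u),\qquad\Gamma_Eu=K(zI-A)^{-1}x(u).
\]
Hence $\|\Gamma_Fu\|^2=|x(u)|^2$ and $\|\Gamma_Eu\|^2=x(u)^*Yx(u)$. The condition $x(u)\in X$ defines a closed subspace $\mathcal U\subset H^2$ of codimension at most $m$. By \eqref{eq:round},
\begin{equation}\label{eq:dominate}
\|\Gamma_Fu\|^2\le\theta\|\Gamma_Eu\|^2\le\theta\|Eu\|^2,\qquad u\in\mathcal U.
\end{equation}

Let $q$ be the number of columns of $B$. By (S) we can write
\[
G^*G=\theta E^*E+(\eta/q)I\qquad\text{on }\bT.
\]
Multiplication by $G$ is an isomorphism of $H^2$, so $G\,\mathcal U$ is closed and has codimension at most $m$. For $\Psi:=FG^{-1}$ and $v=Gu\in G\,\mathcal U$, the inequality \eqref{eq:dominate} gives $\|\Gamma_\Psi v\|=\|\Gamma_Fu\|\le\|v\|$. We may therefore take $R$ as in (A), and define
\[
\widehat F:=P_-(RG).
\]
Since $\Gamma_{RG}u=\Gamma_R(Gu)$, this Hankel operator has rank at most $m$. By (K), $\widehat F$ is stable of order at most $m$.

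Finally, $F-\widehat F=P_-\big((\Psi-R)G\big)$, and $\|(\Psi-R)G\|_{\mathrm F}\le\|G\|_{\mathrm F}$ at every point of $\bT$. Integrating with respect to normalized arc length, we obtain
\[
\|F-\widehat F\|^2\le\int_\bT\|G\|_{\mathrm F}^2=\theta\|E\|^2+\eta=\theta\cdot\tr(B^*YB)+\eta.\qedhere
\]
\end{proof}

\appendix
\section{}\label{app:hilbert}

Let $\Omega\subset\bR^d$ be finite and nonempty, and let $h(k)$ be the dimension of the restriction of $\cP_k$ to $\Omega$. We show that $h(k)/\binom{k+d}{d}$ is nonincreasing in $k$. Taking for $\Omega$ the support of $\nu$, this gives the bound $h(m-n)/h(m)\ge1/\theta$ used in Lemma~\ref{le:alternative}. The fact is a standard consequence of Macaulay's theory of Hilbert functions, and we include a short proof.

Order the monomials by degree, and lexicographically within each degree. Call a monomial \emph{standard} if its restriction to $\Omega$ is not a linear combination of earlier monomials. Then $h(k)$ is the number of standard monomials of degree at most $k$. The order is compatible with multiplication, so every divisor of a standard monomial is standard.

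We encode a monomial of degree at most $k$, where $k\ge1$, by a vector $\alpha=(\alpha_0,\dots,\alpha_d)\in\bN_0^{d+1}$ of sum $k$, in which $\alpha_1,\dots,\alpha_d$ are the exponents. Draw $\alpha$ uniformly, and then subtract one from the coordinate $l$ with probability $\alpha_l/k$. A given vector $\beta$ of sum $k-1$ is obtained with probability
\[
\binom{k+d}{d}^{-1}\sum_{l=0}^d\frac{\beta_l+1}{k}=\binom{k+d}{d}^{-1}\frac{k+d}{k}=\binom{k-1+d}{d}^{-1}.
\]
Thus $\beta$ is uniform. Its monomial divides that of $\alpha$, so it is standard whenever that of $\alpha$ is. It follows that
\[
h(k-1)\Big/\binom{k-1+d}{d}\ \ge\ h(k)\Big/\binom{k+d}{d}.
\]

\end{document}
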